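\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dm}{\,d\mathfrak m}

\title[Yang-Mills heat flow through type II blowup]{Uniqueness and stability of the Yang-Mills heat flow through type II blowup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Yang-Mills heat flow on $\R^d$, $d\ge 11$, beyond its first singular time. In these dimensions equivariant solutions can blow up by concentrating a steady state $Q$. We prove that they have a global continuation which is unique among all suitable weak solutions. The competing solutions need no symmetry, no smallness and no partial regularity. The continuation is Lipschitz stable, across all its singular times, under perturbations of any size. For compactly supported data it has finitely many singular points on each bounded time interval.

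We also prove that $Q$ and its tangent cone at infinity minimize the Yang-Mills energy among all connections when $d\ge10$. The bound on the dimension is sharp for the cone. The proofs combine a relative energy, which is coercive in the radial gauge, with a relative Pohozaev identity.
\end{abstract}

\maketitle

\section{Introduction}

Let $N\ge d$ and let $B=\sum_\mu B_\mu dx^\mu$ be a connection on the trivial $SO(N)$ bundle over $\R^d$, with curvature $F_B=dB+B\wedge B$. The Yang-Mills heat flow
\begin{equation}\label{YM}
\partial_tB=-D_B^*F_B
\end{equation}
is the gradient flow of $\frac12\int|F_B|^2$. This energy is scale invariant when $d=4$. On closed manifolds of dimension at most four, smooth solutions exist for all time \cite{Rad,Wal}, and in dimension four weak solutions are unique \cite{CH}. For $d\ge5$ there is a local theory in critical spaces \cite{CCH}, but singularities form in finite time.

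The best understood singularities are equivariant. Embed $\mathfrak{so}(d)$ in $\mathfrak{so}(N)$ as a block, and set
\[
A=u(r,t)\,\sigma,\qquad \sigma_\mu^{ij}=\delta_\mu^ix^j-\delta_\mu^jx^i,\qquad r=|x|.
\]
Then \eqref{YM} becomes
\begin{equation}\label{eq-u}
\partial_tu=\partial_r^2u+\frac{d+1}{r}\partial_ru-3(d-2)u^2-(d-2)r^2u^3 .
\end{equation}
For $5\le d\le9$ this equation has explicit self-similar solutions \cite{Wei}, which are stable in the equivariant class \cite{DS,GS}. Non-equivariant solutions converging to them were found in \cite{KL}. For $d\ge10$ there is no self-similar blowup solution \cite{BW}. For $d\ge11$, Bensouilah, Duong and Ghoul \cite{BDG} and Yi \cite{Yi} constructed type II solutions
\begin{equation}\label{typeII}
u(r,t)\sim\frac1{\lambda(t)}Q\Big(\frac r{\sqrt{\lambda(t)}}\Big),\qquad \lambda(t)\sim C\,(T_1-t)^{2\ell/\alpha},\qquad \ell=1,2,\dots
\end{equation}
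Here $Q$ is the ground state, that is, the steady solution with $Q(0)=-1$, and $\alpha$ is given by \eqref{alpha} below.

These results stop at the blowup time. To use the flow geometrically one must continue it, and one needs to know that the data determine the continuation. This is not automatic, since weak solutions of \eqref{YM} can be non-unique in supercritical dimensions \cite{Gas}. In particular, a solution might break its symmetry at the singular point, or come out of it with a bubble other than $Q$. We show that this does not happen.

We call a smooth radial function $u_0$ on $\R^d$ \emph{admissible} if $w_0=1+r^2u_0$ satisfies
\[
\sup_{r>0}\big(|w_0|+|r\partial_rw_0|+|r^2\partial_r^2w_0|\big)<\infty,\qquad \limsup_{r\to\infty}|w_0|\le2 .
\]
All $u_0\in C_0^\infty$ are admissible. So are all smooth compactly supported perturbations of a rescaled ground state, which are the data used in \cite{BDG}. For $d\ge11$, admissible data generate a global equivariant solution $A$ which is smooth for $x\neq0$ and agrees with the classical solution until blowup (Proposition \ref{prop-equiv}).

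A \emph{suitable weak solution} is a distributional solution of \eqref{YM} which satisfies the local energy inequality and the stationarity identity. It is \emph{at finite distance} from $A$ if its difference with $A$ has finite energy and finite dissipation. Both notions are made precise in Definition \ref{def-weak}. We write $\|\cdot\|$ for the norm of $L^2(\R^d)$ and set
\[
\delta_0=\|F_B(0)-F_A(0)\|+\big\|(B(0)-A(0))/|x|\big\| .
\]

\begin{theorem}[Uniqueness and stability through blowup]\label{thm-main}
Let $d\ge11$, let $u_0$ be admissible, and let $T>0$ be arbitrary. Then $A$ is a suitable weak solution on $[0,T]$. Let $B$ be any suitable weak solution on $[0,T]$ at finite distance from $A$. There is a time-dependent gauge transform $\tilde B$ of $B$ such that
\begin{equation}\label{stab}
\sup_{0\le t\le T}\Big(\|F_{\tilde B}(t)-F_A(t)\|+\big\|(\tilde B(t)-A(t))/|x|\big\|\Big)\le C(d,u_0,T)\,\delta_0 .
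\end{equation}
If $B(0)=A(0)$, then $B=A$ on $[0,T]$.
\end{theorem}

The next result describes the continuation. Its hypothesis holds for both classes of data mentioned above.

\begin{theorem}[Structure of the continuation]\label{thm-times}
Let $d\ge11$ and let $u_0$ be admissible, with $r^2|w_0(r)|\to\infty$ as $r\to\infty$. There is a finite set $\mathcal T\subset(0,\infty)$ with the following properties.
\begin{itemize}
\item[$(i)$] Near every positive time outside $\mathcal T$, a time-independent gauge transformation on $\R^d\setminus\{0\}$ turns $A$ into a solution that is smooth on all of $\R^d$.
\item[$(ii)$] For $t\in\mathcal T$ one has $u(r,t)=-r^{-2}+O(r^{-\alpha})$ as $r\to0$.
\end{itemize}
\end{theorem}

Thus the solutions of \cite{BDG} become smooth again immediately after blowup, and they have no other suitable continuation at finite distance.

Our method also gives global information on the ground state and on the cone $A_*=-\sigma/r^2$, which is the pullback of the Levi-Civita connection of $S^{d-1}$.

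\begin{theorem}[Minimality and rigidity of the ground state]\label{thm-Q}
Let $A$ be either $A_*$ or a rescaling of $Q\sigma$.
\begin{itemize}
\item[$(i)$] Let $d\ge10$. If $B,F_B\in L^2_{loc}$ and $B=A$ for $|x|>R$, then
\[\int_{|x|<R}|F_B|^2\ge\int_{|x|<R}|F_A|^2,\]
with equality only if $B$ is gauge equivalent to $A$. For $5\le d\le9$ the cone $A_*$ is not minimizing.
\item[$(ii)$] Let $d\ge10$. Every time-independent suitable weak solution at finite distance from $A$ is gauge equivalent to $A$.
\item[$(iii)$] Let $d\ge11$, and let $B$ be a suitable weak solution at finite distance from $A$ on every interval $[0,T]$. Then \eqref{stab} holds with a constant $C(d)$, and
\[\int_0^\infty\big\|(F_{\tilde B}(t)-F_A)/|x|\big\|^2dt\le C(d)\,\delta_0^2 .\]
\end{itemize}
\end{theorem}

\begin{remark}[Related results]
Uniqueness through singularities is known for the three-dimensional Ricci flow \cite{BK} and for the mean curvature flow at neck singularities \cite{CHH}. We know of no earlier result of this kind for the supercritical Yang-Mills flow. For the harmonic map flow, weak solutions are not unique in general \cite{Cor}, and stationarity is a standard additional requirement \cite{Fel}. Uniqueness for that flow from singular data was studied in \cite{GGM}. Theorem \ref{thm-Q}$(i)$ is the Yang-Mills counterpart of the theorem of J\"ager and Kaul on the equator map \cite{JK}. A different minimizing cone, in dimension five, was treated in \cite{Pet}.
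\end{remark}

\begin{remark}[Novelty and scope of the paper]
Several of our tools are classical: the radial gauge \cite{Uhl}, relative energies \cite{Daf}, uniqueness through Pohozaev identities \cite{KS}, and the use of the zero number after blowup \cite{FMP}. The new point is that, in the radial gauge, the relative energy and the relative Pohozaev identity are both coercive for \emph{all} competitors.

Exact uniqueness is obtained for equivariant data. For other data we prove \eqref{stab}, but we do not construct weak solutions. The case $d=10$ of Theorem \ref{thm-main} remains open, because our proof uses $\alpha<2$.
\end{remark}

\begin{remark}[Structure of the paper]
Sections 2 and 3 contain the setting and the strategy. Section 4 constructs the equivariant flow. Section 5 deduces Theorem \ref{thm-main} from two propositions, which are proved in Sections 6 and 7. Sections 8 and 9 prove Theorems \ref{thm-Q} and \ref{thm-times}. The appendices contain an algebraic lemma and the construction of the radial gauge.
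\end{remark}

\section{Mathematical setting}

We put
\[k=d-4,\qquad \kappa=d-2,\qquad f(w)=\kappa w(1-w^2).\]
For $d\ge10$ the smaller root of $\alpha^2-k\alpha+\kappa=0$ is
\begin{equation}\label{alpha}
\alpha=\tfrac12\big(d-4-\sqrt{d^2-12d+24}\big).
\end{equation}
Thus $\alpha=2$ for $d=10$, and $1<\alpha<1.7$ for $d\ge11$. A prime always denotes $r\partial_r=\partial_s$, where $s=\log r$. Integrals with no domain or measure are over $\R^d$.

On $\mathfrak{so}(N)$ we use $\la\xi,\eta\ra=\frac12\tr(\xi^T\eta)$, and for two-forms $|F|^2=\sum_{i<j}|F_{ij}|^2$. For one-forms,
\[(a\wedge a)_{ij}=[a_i,a_j],\qquad [a\wedge b]_{ij}=[a_i,b_j]-[a_j,b_i],\qquad D_Ba=da+[B\wedge a].\]
For a form $F$ we write $F^r=\iota_{\partial_r}F$ and $F^\top=F-dr\wedge F^r$. We call $F$ \emph{tangential} if $F^r=0$.

Let $\theta=\sigma/r^2$ and $\Omega=-\theta\wedge\theta$. Both are tangential. In an orthonormal basis $e_0=x/r,e_1,\dots,e_{d-1}$, with $L_{ij}=e_ie_j^T-e_je_i^T$, they are
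\[\theta_i=L_{i0}/r,\qquad \Omega_{ij}=L_{ij}/r^2\qquad(1\le i,j\le d-1).\]
With $w=1+r^2u$ we have $A=(w-1)\theta$, and \eqref{eq-u} reads
\begin{equation}\label{eq-w}
r^2w_t=w''+kw'+f(w).
\end{equation}
The cone $A_*$ corresponds to $w=0$. Direct computation gives, for radial $\psi$,
\begin{equation}\label{formulas}
F_A=w_r\,dr\wedge\theta+(1-w^2)\Omega,\quad D_A\theta=-2w\Omega,\quad D_A^*(\psi\theta)=0,\quad D_{A_*}^*(\psi\Omega)=0 .
\end{equation}

\begin{definition}\label{def-weak}
Let $B\in H^1([0,T];L^2_{loc}(\R^d))$, with $F_B(t)$ bounded in $L^2_{loc}$ for $t\in[0,T]$, and put $E_B=\partial_tB$. We call $B$ a \emph{suitable weak solution} if the following hold.
\begin{itemize}
\item[(S1)] For a.e.\ $t$ and all one-forms $\zeta\in C_0^\infty$,
\[\int\la E_B,\zeta\ra+\la F_B,D_B\zeta\ra=0 .\]
\item[(S2)] For all $t$ and all $0\le\chi\in C_0^\infty$,
\[\frac12\int\chi|F_B(t)|^2+\int_0^t\!\!\int\Big(\chi|E_B|^2+\la E_B,\iota_{\nabla\chi}F_B\ra\Big)\le\frac12\int\chi|F_B(0)|^2 .\]
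\item[(S3)] For a.e.\ $t$ and all vector fields $Z\in C_0^\infty$,
\[\int\la E_B,\iota_ZF_B\ra+\sum_{i,j}\la\iota_{\partial_i}F_B,\iota_{\partial_j}F_B\ra\,\partial_iZ^j-\frac12|F_B|^2\operatorname{div}Z=0 .\]
\end{itemize}
It is \emph{at finite distance} from $A$ if
\[\sup_{0\le t\le T}\Big(\Big\|\frac{B-A}{1+r}\Big\|+\|F_B-F_A\|\Big)<\infty,\qquad \int_0^T\|E_B-E_A\|^2dt<\infty .\]
\end{definition}

Smooth solutions satisfy (S1)--(S3). Condition (S3) is (S1) with $\zeta=\iota_ZF_B$, so it is automatic for solutions that are smooth at almost every time.

Throughout, $\eta_j$ is a radial cutoff supported in $\{1/j\le r\le j\}$, equal to $1$ on $\{2/j\le r\le j/2\}$, with $0\le\eta_j\le1$ and $|\eta_j'|\le C$.

\section{Strategy of the proof}

We put $B$ in the radial gauge, so that $a=B-A$ is tangential, and we write
\[X=F_B-F_A=D_Aa+a\wedge a,\qquad Y=E_B-E_A .\]
Then $X^r=r^{-1}\partial_r(ra)$ is \emph{linear} in $a$, and Hardy's inequality bounds $\|a/r\|$ by $\frac2k\|X^r\|$. The energy of $B$, minus its first order expansion at $A$, has density
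\begin{equation}\label{def-h}
h=\tfrac12|X|^2+(1-w^2)\,q,\qquad q=\la\Omega,a\wedge a\ra .
\end{equation}
The sharp algebraic bound $q\ge-\frac\kappa2|a|^2/r^2$ makes $\int h$ coercive when $|w|\le1$ and $\kappa<k^2/4$, that is, when $d\ge10$.

The relative energy grows at most at the rate $\int|w_t|(|X|^2+|a|^2/r^2)$. Gronwall's lemma does not apply directly, because $\sup_r|w_t|$ is not integrable in time near a blowup. However, $|w_t|\le Cr^{-\alpha}$ at all times, and $\alpha<2$. It therefore suffices to control $\|X/r\|$ by the relative dissipation $\|Y\|$, up to lower order terms. This is a nonlinear Rellich inequality. We derive it by subtracting the Pohozaev identities of $B$ and $A$, using that near the origin $w$ is close to a steady state at every scale.

\section{The equivariant flow}

Let $\mathcal K=\{(v,-\beta v):|v|\le1,\ 0\le\beta\le\alpha\}\subset\R^2$.

\begin{lemma}[Steady states]\label{lem-steady}
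Let $d\ge10$. The bounded solutions on $\R$ of $W''+kW'+f(W)=0$ are $0$, $\pm1$ and the translates in $s$ of $\pm w_Q$, where $w_Q=1+r^2Q$. The function $w_Q$ decreases from $1$ to $0$, with $w_Q'<0$. The union $\mathcal O$ of the orbits $(W,W')$ of these solutions is a compact subset of $\mathcal K$.
\end{lemma}

\begin{proof}
The quantity $\frac12W'^2+\frac\kappa2W^2-\frac\kappa4W^4$ has derivative $-kW'^2$. So a nonconstant bounded solution goes from one of the saddles $\pm1$ to $0$. By symmetry we consider the two unstable branches of $+1$.

On the branch with $W>1$, the derivative $W'$ stays positive, since $W''>0$ at a first zero of $W'$. Hence this branch does not reach $0$. On the other branch, $\beta=-W'/W$ is initially small and positive, and
\[\beta'=\beta^2-k\beta+\kappa(1-W^2).\]
For $0<W<1$ the right side is positive at $\beta=0$ and negative at $\beta=\alpha$. Thus $0<\beta<\alpha$ for all $s$, and $W$ decreases to $0$. This branch is $w_Q$.
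\end{proof}

\begin{proposition}\label{prop-equiv}
Let $d\ge11$ and let $u_0$ be admissible. Equation \eqref{eq-w} has a unique bounded solution $w\in C^\infty((0,\infty)\times[0,\infty))$ with initial value $w_0$. It satisfies
\begin{equation}\label{apriori}
|w|+|w'|\le C_0,\qquad |w_t|\le C_0\min\{r^{-\alpha},r^{-2}\},
\end{equation}
\begin{equation}\label{structure}
\sup_{t\ge0}\operatorname{dist}\big((w,w')(r,t),\mathcal O\big)\to0\quad\text{as }r\to0 .
\end{equation}
The connection $A=(w-1)\theta$ is a suitable weak solution.
\end{proposition}

\begin{proof}
The difference of two solutions solves
\[v_t=v_{rr}+\frac{d-3}rv_r+Vv,\qquad V\le\frac\kappa{r^2}.\]
Put $D=d-2-2\alpha$. The functions $r^{-\alpha}$, $r^{-2}$ and $r^{-\alpha}(1+r^2+2Dt)$ are positive supersolutions of every such equation. The last one tends to infinity both as $r\to0$ and as $r\to\infty$. Hence solutions that are bounded on finite time intervals are unique.

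For existence, solve \eqref{eq-w} on $[1/j,j]$ with the boundary values of $w_0$. The solution is bounded by $\max\{1,\sup|w_0|\}$. Let $\gamma\in\{\alpha,2\}$. By admissibility,
\[r^{-2}|w_0''+kw_0'+f(w_0)|\le C_0r^{-\gamma},\]
so $w_0\pm C_0tr^{-\gamma}$ are a supersolution and a subsolution. Therefore $|w(r,\tau)-w_0(r)|\le C_0\tau r^{-\gamma}$. A second comparison gives $|w(r,t+\tau)-w(r,t)|\le C_0\tau r^{-\gamma}$ for all $t$. We let $j\to\infty$, using interior estimates.

The left side of \eqref{eq-w} is now bounded and is $O(r^{2-\alpha})$, uniformly in $t$. Hence $w'$ and $w''$ are bounded. If $s_j\to-\infty$ and $t_j\ge0$, a subsequence of $s\mapsto w(e^{s+s_j},t_j)$ converges in $C^1_{loc}$ to a bounded steady state. This proves \eqref{structure}.

Finally, $|A|\le Cr^{-1}$, $|F_A|\le Cr^{-2}$ and $|E_A|\le Cr^{-1-\alpha}$. Cutting off the ball $\{r<\epsilon\}$ in (S1)--(S3) produces errors $O(\epsilon^{d-4-\alpha})$, which tend to zero.
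\end{proof}

\section{Proof of Theorem \ref{thm-main} without technical details}

In this section $A$ is the solution of Proposition \ref{prop-equiv}, or one of the steady connections of Theorem \ref{thm-Q} with $d\ge10$. The solution $B$ is suitable and at finite distance from $A$.

\subsection{The radial gauge}
The next two lemmas are proved in the appendices.

\begin{lemma}[Algebraic estimates]\label{lem-alg}
Every tangential one-form $a$ satisfies, pointwise,
\[
-\frac\kappa2|a|^2\le r^2q\le|a|^2,\qquad r^2\big|[a\wedge\theta]\big|^2\le2\kappa|a|^2,\qquad r^2\la\Omega,[a\wedge\theta]\ra=-\kappa\la a,\theta\ra .
\]
\end{lemma}

\begin{lemma}[Radial gauge]\label{lem-gauge}
There is $g\in W^{1,2}_{loc}(\R^d\times[0,T];SO(N))$ such that
\[\tilde B=gBg^{-1}-dg\,g^{-1},\qquad \phi=-\partial_tg\,g^{-1}\]
have the following properties.
\begin{itemize}
\item[$(i)$] The form $a=\tilde B-A$ is tangential and weakly continuous in $t$ with values in $L^2_{loc}$.
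\item[$(ii)$] $F_{\tilde B}=gF_Bg^{-1}$ and $E_{\tilde B}:=\partial_t\tilde B-D_{\tilde B}\phi=gE_Bg^{-1}$. Conditions {\rm(S1)--(S3)} hold for $\tilde B$ and $E_{\tilde B}$.
\item[$(iii)$] $X=F_{\tilde B}-F_A$ is bounded in $L^2(\R^d)$, and $Y=E_{\tilde B}-E_A$ belongs to $L^2(\R^d\times[0,T])$. Moreover
\[\|a/r\|\le C\|X\|,\qquad\|\phi/r\|\le C\|Y\|,\qquad \|X(0)\|\le C\delta_0 .\]
\item[$(iv)$] If $B(0)=A(0)$, then $g(0)=\mathrm{Id}$.
\end{itemize}
\end{lemma}

From now on we work with $\tilde B$, and we drop the tilde in Sections 6 and 7. Since $rX^r=\partial_r(ra)$, integration by parts along rays gives
\begin{equation}\label{hardy}
\int(k\omega+\omega')\frac{|a|^2}{r^2}=-2\int\omega\,\frac{\la a,X^r\ra}r
\end{equation}
for every radial $\omega$ with $\omega$ and $\omega'$ bounded.

\subsection{The two main estimates}
Let $h$ be as in \eqref{def-h}, and set
\[\mathcal N=\la X,[a\wedge\theta]\ra-2wq,\qquad\text{so that}\qquad|\mathcal N|\le C\big(|X|^2+|a|^2/r^2\big).\]

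\begin{proposition}[Relative energy inequality]\label{prop-energy}
Let $0\le\chi\in C_0^\infty(\R^d\setminus\{0\})$ be radial. For all $t\in[0,T]$,
\[
\Big[\int\chi h\Big]_0^t+\int_0^t\!\!\int\chi|Y|^2\le\int_0^t\!\!\int\Big(\chi w_t\mathcal N-\chi_r\la Y,X^r\ra+(\chi w_t+\chi_rw_r)\la\theta,[a,\phi]\ra\Big).
\]
\end{proposition}

\begin{proposition}[Nonlinear Rellich inequality]\label{prop-rellich}
Let $d\ge11$. For a.e.\ $t$,
\[\|X/r\|^2+\|a/r^2\|^2\le C\big(\|Y\|^2+\|X\|^2\big).\]
If $A$ is steady, the term $\|X\|^2$ can be omitted and $C$ depends only on $d$.
\end{proposition}

\subsection{Conclusion of the proof}

\emph{Step 1: a coercive functional.}
By \eqref{apriori}, \eqref{structure} and admissibility, the set of $r$ at which $2w^2>\kappa$ for some $t\le T$ lies in a compact subset of $(0,\infty)$. Choose a smooth nondecreasing function $\chi(r)$, equal to $1$ near $0$ and constant near infinity, with $\chi'/\chi$ so large on this subset that
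\[
\max\{\kappa,2w^2\}\,\chi\le\frac{4\kappa}{k^2}\Big(\frac k2\chi'+\frac{k^2}4\chi\Big)\qquad\text{for all }r>0,\ t\le T .
\]
Expanding $\int\chi|X^r+\frac{k}{2r}a|^2\ge0$ and using \eqref{hardy}, we find
\[\int\Big(\frac k2\chi'+\frac{k^2}4\chi\Big)\frac{|a|^2}{r^2}\le\int\chi|X^r|^2 .\]
Lemma \ref{lem-alg} gives $2(1-w^2)q\ge-\max\{\kappa,2w^2\}|a|^2/r^2$. Therefore $H=\int\chi h$ satisfies
\begin{equation}\label{coercive}
\frac12\Big(1-\frac{4\kappa}{k^2}\Big)\|X\|^2\le H\le C\|X\|^2,
\end{equation}
and $4\kappa<k^2$. If $|w|\le1$ we may take $\chi=1$.

\emph{Step 2: removal of the cutoff.}
Apply Proposition \ref{prop-energy} with $\chi\eta_j$. The terms containing $\partial_r\eta_j$ are bounded by
\[C\int_0^T\!\!\int_{\{r\le2/j\}\cup\{r\ge j/2\}}\Big(|Y|\frac{|X|}r+\frac{|\phi|}r\frac{|a|}{r^2}\Big).\]
By Lemma \ref{lem-gauge} and Proposition \ref{prop-rellich}, the integrand is in $L^1(\R^d\times[0,T])$. So these terms tend to zero. Using $|w_t|\le C_0r^{-\alpha}$ and $\|\phi/r\|\le C\|Y\|$ in the other terms, we obtain
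\[
H(t)+\int_0^t\|Y\|^2\le H(0)+C\int_0^t\Big[\int r^{-\alpha}\Big(|X|^2+\frac{|a|^2}{r^2}\Big)+\|Y\|\big(\|X\|+\|r^{-\alpha}a\|\big)\Big].
\]

\emph{Step 3: absorption.}
Since $1<\alpha<2$, for every $\epsilon>0$ we have $r^{-\alpha}+r^{2-2\alpha}\le\epsilon r^{-2}+C_\epsilon$. Take $\epsilon$ small and apply Young's inequality, Proposition \ref{prop-rellich} and \eqref{coercive}. This gives
\[H(t)+\frac12\int_0^t\|Y\|^2\le H(0)+C\int_0^tH .\]
Gronwall's lemma and Lemma \ref{lem-gauge}$(iii)$ yield \eqref{stab}.

If $B(0)=A(0)$, then $X=Y=0$, hence $a=0$ and $\phi=0$. So $g$ does not depend on $t$, and $g=g(0)=\mathrm{Id}$. Thus $B=A$. \qed

\section{The relative identities}

\subsection{Linear terms}
All terms that are linear in $a$ can be expressed through one scalar function. Define $y(r,t)$ by
\[\int_{|x|=r}\la a,\theta\ra=y\int_{|x|=r}|\theta|^2,\]
and let $d\mathfrak m=(d-1)|S^{d-1}|r^{d-3}dr$. In this section $\psi$ is a smooth radial function with compact support in $\{r>0\}$. We have
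\[\int\psi\la a,\theta\ra=\int\psi y\dm,\qquad\int\psi\la X^r,\theta\ra=\int\psi y_r\dm .\]
Write $X=D_{A_*}a+w[a\wedge\theta]+a\wedge a$. The last identities in \eqref{formulas} and in Lemma \ref{lem-alg} give
\begin{equation}\label{lin1}
\int\psi\la\Omega,X\ra=\int\psi q-\int\psi\frac{\kappa w}{r^2}\,y\dm .
\end{equation}
With the formula for $F_A$ and equation \eqref{eq-w}, it follows that
\begin{equation}\label{lin2}
\frac12\int\psi\big(|F_B|^2-|F_A|^2\big)=\int\psi h-\int(\psi w_t+\psi_rw_r)\,y\dm .
\end{equation}
Next, test (S1) with $\psi\theta$ for $B$ and for $A$, and subtract:
\[\int\la Y,\psi\theta\ra=-\int\Big(\la X,\psi_r\,dr\wedge\theta-2w\psi\Omega\ra+\psi\la F_A+X,[a\wedge\theta]\ra\Big).\]
By \eqref{lin1} and Lemma \ref{lem-alg}, this is
\begin{equation}\label{lin3}
\int\la Y,\psi\theta\ra=\int y\,\mathcal L\psi\dm-\int\psi\mathcal N,\qquad \mathcal L=\partial_r^2+\frac{d-3}r\partial_r+\frac{\kappa(1-3w^2)}{r^2}.
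\end{equation}
The operator $\mathcal L$ is the linearization of \eqref{eq-w}, so $\mathcal Lw_t=w_{tt}$.

\subsection{Proof of Proposition \ref{prop-energy}}
Let $\psi=\chi w_t+\chi_rw_r$. On the support of $\chi$ the solution $A$ is smooth, so it satisfies (S2) with equality. Subtract this equality from (S2) for $B$, and use \eqref{lin2}:
\[
\Big[\int\chi h-\int\psi y\dm\Big]_0^t+\int_0^t\Big\{\int\Big(\chi|Y|^2+\chi_r\la Y,X^r\ra+(\psi+\chi w_t)\la Y,\theta\ra\Big)+\int\chi_rw_ty_r\dm\Big\}\le0 .
\]
We have $\partial_ta=Y+D_A\phi+[a,\phi]$ and $D_A^*(\psi\theta)=0$. Hence the continuous function $t\mapsto\int\psi y\dm$ has derivative
\[\int\psi_ty\dm+\int\psi\la Y,\theta\ra+\int\psi\la\theta,[a,\phi]\ra .\]
Insert this in the previous inequality. The terms $\psi\la Y,\theta\ra$ cancel, and we evaluate $\int\chi w_t\la Y,\theta\ra$ by \eqref{lin3}. We get the stated inequality, with the additional term
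\[\int_0^t\!\!\int\Big(y\big(\mathcal L(\chi w_t)-\psi_t\big)+\chi_rw_ty_r\Big)\dm\]
on the left. Since $\mathcal Lw_t=w_{tt}$,
\[\mathcal L(\chi w_t)-\psi_t=r^{3-d}\partial_r\big(r^{d-3}\chi_rw_t\big).\]
So the additional term vanishes after an integration by parts. \qed

\subsection{The relative Pohozaev identity}

\begin{lemma}\label{lem-poho}
For a.e.\ $t$ and every radial $\omega\in C_0^\infty(\R^d\setminus\{0\})$,
\begin{equation}\label{poho}
\int\omega r\la Y,X^r\ra=\int\Big(\frac{k\omega-\omega'}2|X^r|^2+(k\omega+\omega')\Big(\frac12|X^\top|^2+(1-w^2)q\Big)+\omega w'\mathcal N\Big).
\end{equation}
\end{lemma}

\begin{proof}
Define the bilinear form
\[\mathcal S(F,G)=\int(k\omega-\omega')\la F^r,G^r\ra+(k\omega+\omega')\la F^\top,G^\top\ra .\]
Condition (S3) with $Z=\omega x$ says that $\int\omega r\la E_B,F_B^r\ra=\frac12\mathcal S(F_B,F_B)$. The same holds for $A$. Subtracting,
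\[
\int\omega r\la Y,X^r\ra+\int\la Y,\omega w'\theta\ra+\int\omega w_ty'\dm=\frac12\mathcal S(X,X)+\mathcal S(F_A,X).
\]
By \eqref{lin1},
\[
\mathcal S(F_A,X)=\int(k\omega+\omega')(1-w^2)q+\int\Big((k\omega-\omega')w'y'-(k\omega+\omega')f(w)y\Big)\frac{d\mathfrak m}{r^2}.
\]
We evaluate $\int\la Y,\omega w'\theta\ra$ by \eqref{lin3}. It then remains to check that the terms in $y$ cancel.

Note that $r^{-2}d\mathfrak m$ is a constant multiple of $e^{ks}ds$. By \eqref{eq-w}, the terms in $y$ on the left are
\[
\int\big(y\,\mathcal L(\omega w')+\omega w_ty'\big)\dm=\int\Big(-y'(\omega w')'+\omega y\,\partial_s\big(f(w)\big)+\omega y'\big(w''+kw'+f(w)\big)\Big)\frac{d\mathfrak m}{r^2}.
\]
Integrating the middle term by parts gives exactly the terms in $y$ in $\mathcal S(F_A,X)$.
\end{proof}

\section{Control near the origin}

We prove Proposition \ref{prop-rellich}. Recall that $k\ge7$, $\kappa=k+2$ and $\alpha<1.7$. For $0<\epsilon<1$ let $\omega=(r^2+\epsilon^2)^{-1}$, and define $m(r)$ by $k\omega+\omega'=m\omega$. Then $k-2\le m\le k$.

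Apply \eqref{poho} to $\omega\eta_j$ and let $j\to\infty$. This is allowed because $\omega$ and $r\omega$ are bounded and $X,Y,a/r\in L^2$. We obtain
\begin{equation}\label{poho2}
\int\omega r\la Y,X^r\ra=\int\omega\,G(w,w'),
\end{equation}
where
\[
G(v,z)=\Big(k-\frac m2\Big)|X^r|^2+\frac m2|X^\top|^2+\big(m(1-v^2)-2vz\big)q+z\la X^\top,[a\wedge\theta]\ra .
\]

\emph{Step 1: a pointwise bound.}
Let $(v,z)=(v,-\beta v)\in\mathcal K$. The coefficient of $q$ is $m(1-v^2)+2\beta v^2\ge0$. By Lemma \ref{lem-alg},
\[\big|z\la X^\top,[a\wedge\theta]\ra\big|\le\frac{m-\frac12}2|X^\top|^2+\frac{\kappa\beta^2v^2}{m-\frac12}\frac{|a|^2}{r^2}.\]
Hence
\[
G(v,z)\ge\Big(k-\frac m2\Big)|X^r|^2+\frac14|X^\top|^2-\frac\kappa2\Big[m-v^2\Big(m-2\beta-\frac{2\beta^2}{m-\frac12}\Big)\Big]\frac{|a|^2}{r^2}.
\]
Since $m\ge5$ and $\alpha<1.7$, we have
\begin{equation}\label{cond}
m\ge2\alpha+\frac{2\alpha^2}{m-\frac12}.
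\end{equation}
It follows that
\begin{equation}\label{pointwise}
G(v,z)\ge\Big(k-\frac m2\Big)|X^r|^2+\frac14|X^\top|^2-\frac{\kappa m}2\frac{|a|^2}{r^2}\qquad\text{for }(v,z)\in\mathcal K .
\end{equation}

\emph{Step 2: Hardy's inequality.}
By \eqref{hardy} and the Cauchy-Schwarz inequality,
\begin{equation}\label{hardy2}
\int m\,\omega\frac{|a|^2}{r^2}\le\int\frac4m\,\omega|X^r|^2 .
\end{equation}
The function $m\mapsto k-\frac m2-\frac{2\kappa}m$ is concave. Its values at $m=k$ and $m=k-2$ are
\[\frac k2-2-\frac4k\qquad\text{and}\qquad\frac k2-1-\frac8{k-2},\]
and both exceed $\frac14$ for $k\ge7$. So the integral of the right side of \eqref{pointwise} against $\omega$ is at least $\frac14\int\omega|X|^2$.

\emph{Step 3: conclusion.}
Let $\delta(r)=\sup_t\operatorname{dist}((w,w')(r,t),\mathcal K)$. This function is bounded, and it tends to zero as $r\to0$ by \eqref{structure}. Replacing $(w,w')$ by a nearest point of $\mathcal K$ changes $G$ by at most $C\delta(r)(|X|^2+|a|^2/r^2)$. Since $\omega r^2\le1$, identity \eqref{poho2} gives
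\[
\frac14\int\omega|X|^2\le\|Y\|\Big(\int\omega|X|^2\Big)^{1/2}+C\int\delta(r)\,\omega\Big(|X|^2+\frac{|a|^2}{r^2}\Big).
\]
Choose $r_0$ so small that, by \eqref{hardy2}, the contribution of $\{r<r_0\}$ to the last term is at most $\frac18\int\omega|X|^2$. The contribution of $\{r\ge r_0\}$ is at most $Cr_0^{-2}\|X\|^2$. Thus
\[\int\omega|X|^2\le C(\|Y\|^2+\|X\|^2)\]
uniformly in $\epsilon$. We use \eqref{hardy2} once more and let $\epsilon\to0$. If $A$ is steady, then $\delta=0$ by Lemma \ref{lem-steady}, and the term $\|X\|^2$ does not appear. \qed

\section{Minimality and rigidity of the ground state}

We prove Theorem \ref{thm-Q}. Here $w_t=0$ and $(w,w')\in\mathcal K$. In particular \eqref{coercive} holds with $\chi=1$ for $d\ge10$.

\emph{Proof of $(i)$.} The construction of the radial gauge at a fixed time, and the identity \eqref{lin2}, use no equation for $B$. The gauge transformation is the identity for $r>R$, so $a=0$ there. Apply \eqref{lin2} with $\psi=\eta_j$. For large $j$ the last term is bounded by
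\[C\int_{r\le2/j}r^{-3}|a|\le Cj^{-k/2}\|a/r\| .\]
Letting $j\to\infty$ and using \eqref{coercive}, we get
\[\int_{|x|<R}\big(|F_B|^2-|F_A|^2\big)=2\int h\ge\Big(1-\frac{4\kappa}{k^2}\Big)\|X\|^2 .\]
Equality of the energies forces $X=0$, hence $a=0$.

For $5\le d\le9$, the second variation of the energy at $A_*$ in the direction $v(r)\theta$ is $\int(v_r^2-\kappa v^2/r^2)\dm$. Now $\kappa>k^2/4$, and $k^2/4$ is the optimal Hardy constant. So the second variation is negative for some $v\in C_0^\infty(0,R)$.

\emph{Proof of $(ii)$.} Here $Y=0$. We repeat Steps 1 and 2 of Section 7 with $\omega=1$ and $m=k$. For all $d\ge10$, condition \eqref{cond} holds and $\frac k2-\frac{2\kappa}k\ge\frac13$. Then \eqref{poho2} gives $0\ge\frac14\|X\|^2$, so $a=0$.

\emph{Proof of $(iii)$.} Take $\chi=1$ in Section 5.3. Since $w_t=0$, Step 2 there gives
\[H(t)+\int_0^t\|Y\|^2\le H(0).\]
We conclude by \eqref{coercive} and the last statement of Proposition \ref{prop-rellich}. \qed

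\section{The singular times}

We prove Theorem \ref{thm-times}. By \eqref{structure} and Lemma \ref{lem-steady}, each level $v$ with $0<|v|<1$ has the following property: for small $r$, uniformly in $t$, the product $ww'$ is negative wherever $w=v$. Also, all limit points of $w(r,t)$ as $r\to0$ lie in $[-1,1]$. Hence $w(0^+,t)$ exists for every $t$. It belongs to $\{0,\pm1\}$, since otherwise $w'$ would have a nonzero limit. We define
\[\mathcal T=\{t:\ w(0^+,t)=0\}.\]

\emph{Step 1: regular times.}
The gauge transformation $\mathrm{Id}-2xx^T/r^2$ changes $w$ into $-w$. After composition with a constant reflection it takes values in $SO(d)$. So it suffices to treat the case $w(0^+,t_0)=1$.

Fix a small $r_1$ with $w(r_1,t_0)>\frac34$. Then $w(r_1,t)>\frac34$ for $t$ in a neighborhood $I$ of $t_0$. By the property above, $w>\frac34$ on $(0,r_1]\times I$. There $v=w-1$ solves
\[v''+kv'-\kappa w(1+w)v=O(r^{2-\alpha}),\qquad \kappa w(1+w)\ge\kappa .\]
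At each fixed time, comparison with $Cr^{2-\alpha}+\epsilon r^{-1}$ gives $|v|\le Cr^{2-\alpha}$. So $u=v/r^2$ is $O(r^{-\alpha})$, uniformly for $t\in I$.

By \eqref{eq-u}, $u$ solves a heat equation in a punctured ball of $\R^{d+2}$, with a potential that is $O(r^{-\alpha})$. The equation extends across the origin in the sense of distributions. Since $\alpha<2$, the potential is bounded in $L^p$ for some $p>\frac{d+2}2$. Parabolic regularity shows that $u$ is smooth. This proves $(i)$.

\emph{Step 2: singular times.}
Let $t_0\in\mathcal T$. At time $t_0$,
\[w''+kw'+\kappa w=r^2w_t+\kappa w^3 .\]
Both characteristic roots are real and negative. So a solution that is bounded as $s\to-\infty$ is the convolution of the right side with a positive kernel, supported in $s\ge0$ and of mass $1/\kappa$. Hence $M(r)=\sup_{(0,r]}|w(\cdot,t_0)|$ satisfies $M\le Cr^{2-\alpha}+M^3$. Since $M(0^+)=0$, we get
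\begin{equation}\label{small}
|w(r,t_0)|\le Cr^{2-\alpha}.
\end{equation}
This is $(ii)$.

\emph{Step 3: the zero number.}
Let $z(t)$ be the number of sign changes of $w(\cdot,t)$ on $(0,\infty)$. By \eqref{apriori} and the hypothesis on $w_0$, the function $w$ does not vanish for large $r$, locally uniformly in $t$. By Step 1, for small $t$ it does not vanish near $r=0$, and $t\notin\mathcal T$. The Sturm theorem \cite{Ang} states that, on a compact interval with nonvanishing boundary values, the number of zeros is finite at positive times and nonincreasing. Hence $z(t)<\infty$ for small $t>0$.

To compare two arbitrary times, restart the flow at the earlier one on intervals exhausting $(0,\infty)$, with constant Dirichlet data. For these problems the number of sign changes does not increase. Their solutions converge to $w$, by the uniqueness in Proposition \ref{prop-equiv}. So $z$ is nonincreasing, and it has finitely many jumps away from $t=0$.

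\emph{Step 4: $z$ jumps at every singular time.}
Suppose that $z$ is constant near $t_0\in\mathcal T$. Choose $z(t_0)+1$ points at which $w(\cdot,t_0)$ has alternating signs. These signs persist for nearby times. So $w$ cannot change sign to the left of the first point. By symmetry and the strong maximum principle, we may assume that $w>0$ on $(0,r_0]\times[t_0-r_0^2,t_0]$, with $r_0$ small.

The function $v=r^\alpha w$ solves
\[v_t=v_{rr}+\frac{D-1}rv_r-\frac{\kappa w^2}{r^2}v,\qquad D=d-2-2\alpha>5 .\]
Consider the region $\{\sqrt{t_0-t}\le r\le r_0,\ t<t_0\}$. There \eqref{small} and \eqref{apriori} give $|w|\le Cr^{2-\alpha}$, so $\kappa w^2\le1$ if $r_0$ is small. In this region $\underline v=r-(t_0-t)/r$ is nonnegative and satisfies
\[\underline v_t-\underline v_{rr}-\frac{D-1}r\underline v_r+\frac{\kappa w^2}{r^2}\underline v\le\frac{3-D}r<0 .\]
It vanishes on $r=\sqrt{t_0-t}$, while $v$ has a positive lower bound on $r=r_0$. Thus $v\ge c\,\underline v$ for some $c>0$. Letting $t\to t_0$ gives $v(r,t_0)\ge cr$. This contradicts \eqref{small}, which says that $v(r,t_0)=O(r^2)$. Hence $\mathcal T$ is finite. \qed

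\appendix

\section{Proof of Lemma \ref{lem-alg}}

We may take $r=1$. Let $n=d-1$, so that $\kappa=n-1$, and complete $e_0,\dots,e_n$ to an orthonormal basis of $\R^N$. The indices $i,j$ run over $1,\dots,n$. For each of the $N$ indices $p$, define an $n\times n$ matrix by $M^p_{ij}=(a_i)_{jp}$. With the Frobenius norm on these matrices,
\[
2q=\sum_{i,j}[a_i,a_j]_{ij}=\sum_p\big(\tr(M^pM^p)-(\tr M^p)^2\big),\qquad |a|^2\ge\frac12\sum_{1\le p\le n}|M^p|^2+\sum_{\text{other }p}|M^p|^2 .
\]
The bound $q\le|a|^2$ follows at once.

For the lower bound, the quadratic form $(\tr M)^2-\tr(MM)$ has eigenvalue $n-1$ on multiples of the identity, $-1$ on traceless symmetric matrices, and $1$ on skew matrices. So it is at most $\kappa|M|^2$. We use this for $p\notin\{1,\dots,n\}$.

For $1\le p\le n$, the tensor $T_{ijp}=M^p_{ij}$ is skew in $j,p$. Write $T=T^0+T^1$, where
\[T^1_{ijp}=\frac{\delta_{ij}v_p-\delta_{ip}v_j}{n-1},\qquad v_p=\tr M^p,\]
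and $T^0$ is trace free. This splitting is orthogonal both for the norm and for the quadratic form $|v|^2-\sum T_{ijp}T_{jip}$. The form equals $\frac{n-2}2|T^1|^2$ on $T^1$, and it is at most $|T^0|^2$ on $T^0$. So it is at most $\frac\kappa2|T|^2$. Adding the two contributions gives $2q\ge-\kappa|a|^2$.

Equality holds for $a=\theta$. Thus $\theta$ lies in the kernel of the nonnegative quadratic form $2q+\kappa|a|^2$, and polarization gives the third assertion.

Finally, $\operatorname{ad}L_{j0}$ is skew-adjoint with eigenvalues $0$ and $\pm\sqrt{-1}$, so it has norm one. Hence
\[\big|[a\wedge\theta]\big|^2\le2\sum_{i\ne j}\big|[a_i,L_{j0}]\big|^2\le2(n-1)|a|^2 .\qquad\qed\]

\section{Proof of Lemma \ref{lem-gauge}}

\emph{Construction at a fixed time.} Let $b=B-A$. Since $b/(1+r)\in L^2$ and $d>4$, the form $b$ is integrable at infinity along almost every ray. On such rays we solve
\[\partial_rg=g\,b^r,\qquad g\to\mathrm{Id}\ \text{ as }r\to\infty .\]
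This gives $(iv)$. We have $|g-\mathrm{Id}|\le C\int_r^\infty|b^r|d\rho$. Hardy's inequality and the boundedness of $g$ give
\[\|(g-\mathrm{Id})/r^2\|\le C\|b/r\|,\qquad \|(g-\mathrm{Id})/r^2\|\le C+C\|b/(1+r)\| .\]
Since $|F_A|\le Cr^{-2}$, the form $X=gF_Bg^{-1}-F_A$ is bounded in $L^2$, and $\|X(0)\|\le C\delta_0$. Define
\begin{equation}\label{a-formula}
a=-\frac1r\int_r^\infty\rho\,X^r\,d\rho,
\end{equation}
where the Cartesian components are integrated along rays. This form is tangential, and $\|a/r\|\le\frac2k\|X^r\|$ by Hardy's inequality.

We claim that
\begin{equation}\label{dg}
dg=gB-(A+a)g .
\end{equation}
If $b$ is smooth with bounded support, this is the usual formula for the radial gauge. In general,
\[db=(F_B-F_A)-[A\wedge b]-b\wedge b\]
belongs to $L^1(\{r>\epsilon\},r^{2-d}dx)$ for every $\epsilon>0$. By truncation and mollification we find smooth forms $b_j$ with bounded support such that $(b_j-b)/(1+r)\to0$ in $L^2$, and $F_{A+b_j}-F_A\to F_B-F_A$ in these weighted $L^1$ spaces. The corresponding gauge transformations satisfy
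\[\|g_j-g\|_{L^2(S^{d-1})}(r)\le C_\epsilon\,r^{-k/2}\|(b_j-b)/(1+r)\|\qquad\text{for }r\ge\epsilon .\]
Hence $X_j\to X$ in the same weighted $L^1$ spaces, and $a_j\to a$ in $L^1_{loc}(\R^d\setminus\{0\})$ by \eqref{a-formula}. This proves \eqref{dg} away from the origin. Since $g$ is bounded, it holds on $\R^d$. Thus $g$ is bounded in $W^{1,2}_{loc}$, uniformly in $t$, and $\tilde B=A+a$.

\emph{Time derivative.} We have $\partial_tb^r=(E_B-E_A)^r\in L^2(\R^d\times[0,T])$, and $E_A$ is tangential. Differentiating the equation for $g$ with respect to $t$ on almost every ray gives
\[\phi=\int_r^\infty Y^rd\rho,\qquad Y=gE_Bg^{-1}-E_A .\]
The bound $|E_A|\le C\min\{r^{-1-\alpha},r^{-3}\}$ and the estimates on $g-\mathrm{Id}$ show that $Y\in L^2(\R^d\times[0,T])$. Hardy's inequality gives $\|\phi/r\|\le C\|Y\|$. In particular $g$ is continuous in time with values in $L^2_{loc}$. As it is bounded in $W^{1,2}_{loc}$, the form $\tilde B$ is weakly continuous.

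\emph{Gauge covariance.} Regard $B$ as a connection in space-time. Then $g,g^{-1}\in W^{1,2}_{loc}\cap L^\infty$, $B\in L^2_{loc}$, and the space-time differential of $B$ is in $L^1_{loc}$. So the Leibniz rule applies, and it gives the two identities in $(ii)$. Conditions (S2) and (S3) involve only gauge invariant quantities. By approximation, (S1) extends to compactly supported test forms in $W^{1,2}\cap L^\infty$. Taking $g^{-1}\zeta g$ as test form gives (S1) for $\tilde B$. \qed

\end{document}
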